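\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Db}{\mathsf D}
\newcommand{\Irr}{\mathsf{Irr}}
\newcommand{\IW}{{}^IW}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
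\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GK}{GKdim}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}

\title{Composition factors of generalized Verma modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\fg$ be a complex reductive Lie algebra with a parabolic subalgebra $\fp=\fl\oplus\fu$. For a simple $\fl$-module $V$, let $\Delta(V)$ be the induced generalized Verma module and $L(V)$ its simple quotient. We determine all composition multiplicities of $\Delta(V)$ whenever $V$ is holonomic, in every type and for every central character. They are given by a recursion of Kazhdan--Lusztig type, whose input is the effect of translation functors on $\fl$-modules. For regular central character we show that the $\fu$-cohomology of $L(V)$ is semi-simple and that the recursion computes it. We also show that, for regular central character, the same recursion gives the rough structure of $\Delta(V)$ for every simple $V$, holonomic or not.
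\end{abstract}

\section{Introduction}

Let $\fg=\fn^-\oplus\fh\oplus\fn$ be a complex reductive Lie algebra with root system $R$, Weyl group $W$ and simple reflections $S$. To $I\subseteq S$ corresponds a parabolic subalgebra $\fp=\fl\oplus\fu$. We write $R_I$ and $R_\fu$ for the roots of $\fl$ and of $\fu$, and $W_I$ for the Weyl group of $\fl$. For an $\fl$-module $V$, on which we let $\fu$ act by zero, put
\[
	\Delta(V)=\cU(\fg)\otimes_{\cU(\fp)}V.
\]
If $V$ is simple, $\Delta(V)$ is called a \emph{generalized Verma module}. It has a unique simple quotient $L(V)$, and each of its simple subquotients is of the form $L(N)$. The basic question about these modules is: what are the multiplicities $[\Delta(V):L(N)]$?

When $V$ is a highest weight module, the answer is contained in the Kazhdan--Lusztig conjecture~\cite{KL}, proved in~\cite{BB1,BK}. It is also known for Whittaker modules (\cite{MSo,Ba}, with geometric proofs in~\cite{Ro,Zh}). For general $V$, the established method compares $\Delta(V)$ with a module in category $\cO$ by means of Harish-Chandra bimodules. That method needs positive answers to Kostant's problem, which asks whether the enveloping algebra maps onto the ad-finite endomorphisms of a module. This application is one of the reasons given by K\aa hrstr\"om~\cite{Ka} for studying Kostant's problem.

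The method was carried out by Khomenko and Mazorchuk~\cite{KM} for $V$ with minimal annihilator, and by Mazorchuk and Stroppel~\cite{MSt} for arbitrary simple $V$ in type $A$. It yields the \emph{rough structure} of $\Delta(V)$, which concerns only those $L(N)$ for which $N$ is as large as $V$. The other multiplicities, the \emph{fine structure}, are not determined by $\Ann V$. As far as we know, no general formula for them has been available in any type.

In this paper we determine the fine structure when $V$ is \emph{holonomic}, meaning that the corresponding simple twisted $\cD$-module on the flag variety of $\fl$ is holonomic. Neither regular singularities nor any equivariance is assumed. Highest weight, Harish-Chandra and Whittaker modules are holonomic, as are all simple $\mathfrak{sl}_2$-modules. We do not solve Kostant's problem, and the proofs make no use of it.

To state the result we need some notation. A weight $\mu\in\fh^*$ is \emph{antidominant} if $\pair{\mu}{\gamma}\notin\bbZ_{>0}$ for all $\gamma\in R^+$, and \emph{$\fl$-antidominant} if this holds for all $\gamma\in R_I^+$. Let $\chi_\mu$ be the central character of an $\fl$-module of highest weight $\mu-\rho$. Fix a regular antidominant weight $\lambda$, let $R_\lambda$ be its integral root system, and let $\Pi_\lambda$ be the base of $R_\lambda^+=R_\lambda\cap R^+$. Let $\Irr$ be the set of isomorphism classes of simple holonomic $\fl$-modules with central character $\chi_\mu$ for some $\mu\in W\lambda$.

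Given $N\in\Irr$, choose $y\in W$ such that $\mu=y\lambda$ is $\fl$-antidominant and $\chi_\mu$ is the central character of $N$. Set
\[
	\ell(N)=\#\bigl\{\,\gamma\in R_\fu\;\big|\;\pair{\mu}{\gamma}\in\bbZ_{>0}\,\bigr\}.
\]
For $\alpha\in\Pi_\lambda$ put $\beta=y\alpha$. If $\beta\notin R_I$, let $N^\alpha\in\Irr$ be the image of $N$ under the translation equivalence from $\mu$ to $s_\beta\mu$. If $\beta\in R_I$, let $\theta_\beta$ be the translation of $\fl$-modules through the $\beta$-wall. We define an operator $C_\alpha$ on the free $\bbZ[v,v^{-1}]$-module with basis $\Irr$ by
\begin{equation}\label{eq:C}
	[N]\,C_\alpha=
	\begin{cases}
		[N^\alpha]+v[N] & \text{if }\beta\in R_\fu,\\
		[N^\alpha]+v^{-1}[N] & \text{if }-\beta\in R_\fu,\\
		(v+v^{-1})[N] & \text{if }\beta\in R_I\text{ and }\theta_\beta N=0,\\
		[\theta_\beta N]-2[N] & \text{if }\beta\in R_I\text{ and }\theta_\beta N\neq0.
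	\end{cases}
\end{equation}
Here $[\theta_\beta N]$ is the sum of the composition factors of $\theta_\beta N$. Only $\fl$-modules enter this definition. In the first case we say that $\alpha$ \emph{raises} $N$. Then $\ell(N^\alpha)=\ell(N)+1$, and every element of $\Irr$ with $\ell>0$ is obtained by raising another.

\begin{theorem}\label{thm:main}
	For every $V\in\Irr$, the $\fl$-modules $H^k(\fu,L(V))$ are finite direct sums of modules from $\Irr$. The linear map $h$ given by
	\[
		h[V]=\sum_k v^k\bigl[H^k(\fu,L(V))\bigr]=\sum_{N\in\Irr}p_{N,V}(v)\,[N]
	\]
	has the following properties.
	\begin{enumerate}[\upshape(a)]
		\item $h[V]-[V]$ is a sum of terms $v^k[N]$ with $k>0$ and $\ell(N)<\ell(V)$.
		\item If $\alpha$ raises $V$, then $h[V]\,C_\alpha=h(a)$, where $a\in\bbZ\,\Irr$ is the coefficient of $v^0$ in $h[V]\,C_\alpha$.
	\end{enumerate}
\end{theorem}

These properties compute $h$ in finitely many steps. Indeed, (a) gives $h[V]=[V]$ when $\ell(V)=0$. In (b), the element $a-[V^\alpha]$ involves only modules $N$ with $\ell(N)\leq\ell(V)$, so one can solve for $h[V^\alpha]$.

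\begin{corollary}\label{cor:main}
	For $V\in\Irr$ the module $\Delta(V)$ has finite length, and
	\[
		[L(V)]=\sum_{N\in\Irr}p_{N,V}(-1)\,[\Delta(N)].
	\]
	Hence the multiplicities $[\Delta(V):L(N)]$ form the inverse of the unitriangular matrix $\bigl(p_{N,V}(-1)\bigr)$.
\end{corollary}

Singular central characters are treated in Corollary~\ref{cor:singular}.

Our proof follows Vogan's approach~\cite{Vo} to the Kazhdan--Lusztig conjecture. The induction starts from the modules with $\ell(V)=0$, for which $\Delta(V)$ is simple. These are the analogues of the induced modules in~\cite[Section~3]{Ka}. The inductive step has two ingredients. The first is a semi-simplicity statement for wall-crossing, which we deduce from Mochizuki's decomposition theorem~\cite{Mo}. The second is the degeneration of certain long exact sequences. In category $\cO$ this follows from parity, but general holonomic modules come with no parity. We therefore run the parity argument on the \emph{kernels} of the functors involved, and apply these functors to $V$ only afterwards.

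Parity arguments for such kernels are well known; see~\cite{LY} for the twisted setting. In the integral case, our Lemma~\ref{lem:parity} is close to the theorem of Grojnowski and Haiman on hybrid Kazhdan--Lusztig bases (\cite{GH}, see also~\cite{MSr}). The recursion has the same form as the induction of $W$-graphs of Howlett and Yin~\cite{HY}. Translation functors were studied in~\cite{MMM} for simple modules that are holonomic in the sense of Gelfand--Kirillov dimension.

If $V$ is not holonomic, its tensor product with a finite dimensional module may have infinite length~\cite{St}, and we do not determine the fine structure. In Section~\ref{sec:rough} we show that the recursion still gives the rough structure, for every simple $V$ and in every type, when the central character is regular. Section~\ref{sec:examples} contains two explicit calculations.

\section{Notation and preliminaries}

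Let $G$ be a connected reductive group with Lie algebra $\fg$ and simply connected derived group. Let $B$, $P_I$ and $G_I$ be the connected subgroups with Lie algebras $\fh\oplus\fn$, $\fp$ and $\fl$, and let $\Lambda$ be the character lattice of $B$. The letter $E$ always denotes a finite dimensional algebraic representation. Put $X=G/B$ and $Y=P_I/B$, so that $Y$ is the flag variety of $G_I$, and let $i\colon Y\to X$ be the inclusion. What we recall for $\fg$ and $X$ applies equally to $\fl$ and $Y$. We use the same $\rho$ for both, which only shifts parameters by a $W_I$-invariant weight.

For $\lambda\in\fh^*$, let $\cU_\lambda$ be the quotient of $\cU(\fg)$ by the annihilator of the Verma module of highest weight $\lambda-\rho$. We normalize the homogeneous sheaf $\cD_\lambda$ of twisted differential operators on $X$ so that this Verma module is the space of sections of the simple $\cD_\lambda$-module supported at the base point. Thus $\cD_{-\rho}$ is untwisted. Let $\Db(X,\lambda)$ be the bounded derived category of $\cD_\lambda$-modules with holonomic cohomology. An object is \emph{semi-simple} if it is a direct sum of shifts of simple modules. For $\nu\in\Lambda$, tensoring with a line bundle gives an equivalence $\cM\mapsto\cM(\nu)$ onto $\Db(X,\lambda+\nu)$. The functors $f_*$ and $f^!$ are derived, and we use base change and the projection formula freely (see~\cite{HTT}).

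For $w\in W$, let $p_1,p_2$ be the maps from $Z_w=G/(B\cap wBw^{-1})$ to $X$ given by $g\mapsto gB$ and $g\mapsto gwB$. The \emph{intertwining functor} is
\[
	J_w\colon\Db(X,\lambda)\to\Db(X,w\lambda),\qquad
	J_w\cM=p_{1*}(\mathcal T_w\otimes p_2^!\cM)[-l(w)],
\]
where $l(w)$ is the length of $w$ and $\mathcal T_w$ is the homogeneous line bundle, of weight $\rho-w\rho$, that matches the two twists.

We use the following known results. The first three can be found in~\cite{BB1,BB2,Mi}, together with~\cite[Kapitel~2]{Ja1} for translation functors. The fourth is Mochizuki's theorem~\cite{Mo}.

\begin{enumerate}[(F1)]
	\item We have $R\Gamma(\cD_\lambda)=\cU_\lambda$. If $\lambda$ is antidominant, $\Gamma$ is exact and gives a bijection from the simple $\cD_\lambda$-modules with non-zero sections to the simple $\cU_\lambda$-modules. If $\lambda$ is regular, $R\Gamma$ is an equivalence of bounded derived categories.
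	\item Each $J_w$ is an equivalence, $J_w(\cM(\nu))\cong(J_w\cM)(w\nu)$, and $J_{xy}\cong J_xJ_y$ if $l(xy)=l(x)+l(y)$. If $\lambda$ is antidominant, then $R\Gamma\circ J_w\cong R\Gamma$. If $s=s_\alpha\in S$ and $\alpha\notin R_\lambda$, then $J_s$ is exact and $J_sJ_s\cong\mathrm{id}$.
	\item For a $\cD_\lambda$-module $\cM$, the sheaf $E\otimes\cM$ has a $\fg$-stable filtration with factors $\cM(\nu)$, where $\nu$ runs over the weights of $E$. Suppose that $\lambda$ is regular and antidominant. If $\lambda+\nu$ is antidominant, translation from $\lambda$ to $\lambda+\nu$ takes $\Gamma(\cM)$ to $\Gamma(\cM(\nu))$. If $\cM$ is holonomic and $\alpha\in\Pi_\lambda$, then
	\[
		[\theta_\alpha\Gamma(\cM)]=[R\Gamma(\cM)]+[R\Gamma(\cM(s_\alpha\lambda-\lambda))].
	\]
	\item If $f$ is a projective morphism of smooth quasi-projective varieties and $\cM$ is a semi-simple holonomic algebraic $\cD$-module, then $f_*\cM$ is semi-simple.
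\end{enumerate}

Call the passage from $\lambda$ to $s_\gamma\lambda$, for a simple root $\gamma\notin R_\lambda$, a \emph{non-integral move}. It maps $R_\lambda^+$ onto $R_{s_\gamma\lambda}^+$, so it preserves antidominance.

\begin{lemma}\label{lem:moves}
	Any two antidominant weights in a $W$-orbit are joined by non-integral moves. Any $\alpha\in\Pi_\lambda$ is carried to a simple root of $R$ by some sequence of non-integral moves.
\end{lemma}

\begin{proof}
	Let $\lambda,\lambda'$ be the two weights. An orbit of the integral Weyl group contains exactly one antidominant weight, so we can find $x\in W$ with $x\lambda=\lambda'$ and $xR_\lambda^+=R_{\lambda'}^+$. No inversion of $x$ is integral, so any reduced expression for $x$ gives the required moves.

	If $\alpha\in\Pi_\lambda$ is not simple, take a simple root $\gamma$ with $\pair{\alpha}{\gamma}>0$. It is not integral, since distinct elements of $\Pi_\lambda$ pair non-positively. The corresponding move lowers the height of $\alpha$.
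\end{proof}

By the lemma and (F2), holonomicity of a simple module does not depend on the antidominant weight at which it is localized. By (F2), for any $\lambda$ and $\cM\in\Db(X,\lambda)$ the complex $R\Gamma(\cM)$ also comes from a holonomic complex at an antidominant weight. Its cohomology therefore has finite length, with holonomic factors. By (F3) the same holds for $E\otimes N$ when $N$ is simple and holonomic.

We can now justify the assertions made around~\eqref{eq:C}. The roots $\gamma$ with $\pair{\mu}{\gamma}\in\bbZ_{<0}$ form the positive system $yR_\lambda^+$ of $R_\mu$. It contains $R_I^+\cap R_\mu$, and $\beta$ is simple in it. So if $\beta\in R_I$, then $\beta$ is a simple integral root of $\fl$ and $\theta_\beta$ is defined. Passing from $\mu$ to $s_\beta\mu$ changes this positive system only by replacing $\beta$ with $-\beta$. Hence, if $\pm\beta\in R_\fu$, then $s_\beta\mu$ is $\fl$-antidominant, $\ell(N^\alpha)=\ell(N)\pm1$, and $(N^\alpha)^\alpha=N$. If $\ell(N)>0$, then $yR_\lambda^+$ meets $-R_\fu$, and hence so does its base $y\Pi_\lambda$.

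Another choice of $y$ replaces $(\mu,\beta)$ by a $W_I$-conjugate pair, which gives the same $\ell(N)$ and the same translation functors. Thus $C_\alpha$ is well defined. It is also unchanged when a non-integral move is applied to the pair $(\lambda,\alpha)$.

Now let $s=s_\alpha\in S$ with $\alpha\in R_\lambda$, and let $\pi\colon X\to X_s=G/P_{\{s\}}$ be the projection. If $\pair{\lambda+\rho}{\alpha}=0$, the twist descends to $X_s$, and we put
\[
	B_s=\pi^!\pi_*[-1].
\]
For other $\lambda$ with $\alpha\in R_\lambda$, we transport $B_s$ to $\Db(X,\lambda)$ by a line bundle. By the projection formula, the choice of line bundle does not matter. We also put $K_s\cM=(J_s\cM)(\lambda-s\lambda)$. Both functors commute with twists by line bundles.

\begin{lemma}\label{lem:B}
	\begin{enumerate}[\upshape(a)]
		\item The functor $B_s$ is self-adjoint, $K_sB_s\cong B_s[1]$, and there is a distinguished triangle $\cM[-1]\to B_s\cM\to K_s\cM\to\cM$.
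		\item If $\cM$ is simple, then either $B_s\cM\cong\cM[1]\oplus\cM[-1]$, or $B_s\cM$ is a semi-simple module in degree zero.
		\item Let $\lambda$ be regular and antidominant, and $M=\Gamma(\cM)$. In the first case of {\upshape(b)} we have $\theta_\alpha M=0$. In the second, $[\theta_\alpha M]=2[M]+[\Gamma(B_s\cM)]$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	For (a) and (b) we may assume that the twist descends. The right and left adjoints of $\pi_*$ are $\pi^!$ and $\pi^![-2]$, which gives self-adjointness. The variety $X\times_{X_s}X$ is the union of the diagonal and its open complement $Z_s$, and the corresponding excision triangle gives the stated one. Since $\pi p_1=\pi p_2$ and $p_1$ is an affine line bundle, we have $K_s\pi^!\cong\pi^![1]$.

	Pull-back along a smooth surjection with connected fibres, shifted so as to be exact, is fully faithful on holonomic modules, and its image is closed under subquotients. If $\cM$ is pulled back from $X_s$, the projection formula gives the first case of (b). Otherwise $\pi_*\cM$ has no cohomology in degrees $\pm1$, since by adjunction such cohomology would give a non-zero map between $\cM$ and a pulled-back module. So $\pi_*\cM$ is a module. Its semi-simplicity can be checked after pull-back along $G\to X_s$, which trivializes the twist. It then follows from (F4), applied to $G\times_{X_s}X\to G$.

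	For (c), put $\nu=s\lambda-\lambda$. By (F2) we have $[R\Gamma((K_s\cN)(\nu))]=[R\Gamma(\cN)]$ for all $\cN$. Taking $\cN=B_s\cM$ gives
	$[R\Gamma((B_s\cM)(\nu))]=-[R\Gamma(B_s\cM)]$.
	Taking $\cN=\cM$ and using the triangle then gives
	$[R\Gamma(\cM(\nu))]=[M]+[R\Gamma(B_s\cM)]$.
	By (F3), $[\theta_\alpha M]=2[M]+[R\Gamma(B_s\cM)]$, which proves both assertions.
\end{proof}

\section{Parabolic induction and restriction}

Fix a central element $z$ of $\fl$ with positive integer eigenvalues on $\fu$, and let $\fu^-$ be the opposite nilradical. If $M$ is a simple subquotient of $E\otimes\Delta(V)$, with $V$ simple, then the highest $z$-eigenspace $N$ of $M$ is a simple $\fl$-module. Moreover $M\cong L(N)$ and $H^0(\fu,M)=N$.

The subvariety $Y$ has the open neighbourhood $\exp(\fu^-)\times Y$ in $X$. For a $\cD_\mu$-module $\cV$ on $Y$ we therefore have $i_*\cV=\cU(\fu^-)\otimes\cV$, with $\fu$ acting by zero on $1\otimes\cV$. It follows that, for any $\mu$ and any $\cV$,
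\begin{equation}\label{eq:ind}
	R\Gamma(X,i_*\cV)\cong\Delta\bigl(R\Gamma(Y,\cV)\bigr).
\end{equation}
In particular, $\Delta(V)$ has finite length if $V$ is simple and holonomic.

Let $\IW$ be the set of shortest representatives of the cosets $W_Iy$. For $y\in\IW$ we define the \emph{restriction functor}
\[
	r_y=i^!J_y\colon\Db(X,\lambda)\to\Db(Y,y\lambda).
\]
If $y\neq e$, then $p_1(p_2^{-1}(Y))=P_Iy^{-1}B/B$ does not meet $Y$. So by base change,
\begin{equation}\label{eq:base}
	r_ei_*\cong\mathrm{id},\qquad r_yi_*=0\quad\text{for }y\neq e.
\end{equation}
Note that $y\lambda$ is $\fl$-antidominant if $\lambda$ is antidominant. The next lemma is the parabolic form of the usual comparison between fibres and Lie algebra cohomology.

\begin{lemma}\label{lem:cohomology}
	Let $\lambda$ be regular and antidominant, and let $\cM$ be a holonomic $\cD_\lambda$-module. Then, as $\fl$-modules,
	\[
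		H^k\bigl(\fu,\Gamma(\cM)\bigr)\cong\bigoplus_{y\in\IW}\Gamma\bigl(Y,\cH^k(r_y\cM)\bigr).
	\]
\end{lemma}

\begin{proof}
	Put $M=\Gamma(\cM)$. Let $\cD_y$ be the sheaf of twisted differential operators on $Y$ with parameter $y\lambda$, and let $A_y=\Gamma(\cD_y)$. By adjunction, (F1), (F2) and~\eqref{eq:ind},
	\[
		R\Gamma(Y,r_y\cM)\cong\RHom(i_*\cD_y,J_y\cM)\cong\RHom_{\cU_\lambda}\bigl(\Delta(A_y),M\bigr),
	\]
	where $\fl$ acts through right multiplication on $A_y$.

	The centre $Z(\fg)$ acts on $\cU(\fg)/\cU(\fg)\fu=\Delta(\cU(\fl))$ through the Harish-Chandra homomorphism $Z(\fg)\to Z(\fl)$. Both this module and $\cU(\fg)$ are free over $Z(\fg)$. Since $\lambda$ is regular, the fibre of $Z(\fl)$ over the central character of $M$ is reduced, and its points are the $\chi_{y\lambda}$, $y\in\IW$. Hence
	\[
		\cU_\lambda\otimes^L_{\cU(\fg)}\Delta(\cU(\fl))\cong\bigoplus_y\Delta(A_y).
	\]
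	The sum over $y$ of the complexes above is therefore
	$\RHom_{\fg}(\Delta(\cU(\fl)),M)\cong\RHom_\fu(\bbC,M)$.
\end{proof}

Recall that for $y\in\IW$ and $s\in S$, either $ys\in\IW$ or $ys=ty>y$ for some $t\in I$.

\begin{lemma}\label{lem:recursion}
	Let $\lambda\in\fh^*$, $\cM\in\Db(X,\lambda)$, $y\in\IW$ and $s=s_\alpha\in S$.
	\begin{enumerate}[\upshape(a)]
		\item Let $\alpha\notin R_\lambda$. Then $r_yJ_s\cM\cong r_{ys}\cM$ if $ys\in\IW$, and $r_yJ_s\cM\cong J_tr_y\cM$ if $ys=ty$ with $t\in I$.
		\item Let $\alpha\in R_\lambda$ and $ys=ty$ with $t\in I$. Then $r_yB_s\cM\cong B_tr_y\cM$.
		\item Let $\alpha\in R_\lambda$ and $y<ys\in\IW$, and put $\nu=y\lambda-ys\lambda$. Then $(r_{ys}B_s\cM)(\nu)\cong r_yB_s\cM[1]$, and there is a distinguished triangle
		\begin{equation}\label{eq:triangle}
			r_y\cM[-1]\to r_yB_s\cM\to(r_{ys}\cM)(\nu)\to r_y\cM.
		\end{equation}
	\end{enumerate}
\end{lemma}

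\begin{proof}
	For $t\in I$, the variety $Y$ is a union of fibres of $X\to X_t$. By base change, $i^!$ commutes with $J_t$ and $B_t$.

	In (a), (F2) gives $J_yJ_s\cong J_{ys}$ whether or not $ys>y$. In the second case it also gives $J_{ty}\cong J_tJ_y$. Now apply $i^!$.

	For (c), (F2) gives $r_yK_s\cN\cong(r_{ys}\cN)(\nu)$ for all $\cN$. Now apply $r_y$ to Lemma~\ref{lem:B}(a).

	For (b) it suffices to show that $J_yB_s\cong B_tJ_y$. The root $y\alpha$ is the simple root belonging to $t$. So $P_{\{t\}}\cap yP_{\{s\}}y^{-1}$ contains the common Levi factor of $P_{\{t\}}$ and $yP_{\{s\}}y^{-1}$, and has $B\cap yBy^{-1}$ as a Borel subgroup. Hence
	\[
		Z_y\to G/(P_{\{t\}}\cap yP_{\{s\}}y^{-1})
	\]
	is a $\bbP^1$-bundle, which is a base change of $X\to X_t$ via $p_1$ and of $X\to X_s$ via $p_2$. We may assume that $\pair{\lambda+\rho}{\alpha}=0$. Then $y\lambda+\rho$ and $\rho-y\rho$ are orthogonal to $y\alpha$, so both twists and $\mathcal T_y$ descend. Base change in the two Cartesian squares gives the claim.
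\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By a \emph{step} on $X$ we mean one of the following functors: a twist by a line bundle, $J_s$ for a non-integral $s\in S$, or $B_s$ for an integral $s\in S$. A \emph{word} $F$ is a composite of steps, and $b(F)$ is the number of its factors of the form $B_s$. Steps and words on $Y$ are defined in the same way, with $s\in I$. By (F2) and Lemma~\ref{lem:B}, words preserve semi-simple objects. Each word $F$ has a right adjoint $F^\dagger$, which is a word with $b(F^\dagger)=b(F)$.

We first study words at the level of kernels. Fix $\lambda_0\in\fh^*$, and let $Y'$ be a second copy of $Y$, carrying the twist opposite to that of $\Db(Y,\lambda_0)$. A \emph{kernel} on $X$, or on $Y$, is a holonomic complex on $Y'\times X$, or on $Y'\times Y$, with this twist in the first variable. All the functors introduced so far act on kernels through the second variable. Since $Y'\times X$ is the flag variety of $G_I\times G$, Lemmas~\ref{lem:B} and~\ref{lem:recursion} and formula~\eqref{eq:base} apply to kernels.

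For $\cV\in\Db(Y,\lambda_0)$ and a kernel $\cK$, put
\[
	\cV*\cK=q_{2*}(q_1^!\cV\otimes^!\cK),
\]
where $q_1,q_2$ are the projections and $\otimes^!$ is the $!$-restriction of the external product to the diagonal. By base change and the projection formula, $\cV*(-)$ commutes with words, with $i_*$, and with each $r_y$. Let $j\colon Y\to Y'\times Y$ be the diagonal, let $\omega=\cO_Y[\dim Y]$, and let $\delta=j_*\omega$. This is a kernel with twist $\lambda_0$ in the second variable, and $\cV*\delta\cong\cV$.

We say that a kernel on $Y$ has \emph{parity} $\epsilon\in\bbZ/2$ if it is a finite direct sum of kernels $F(\delta)[n]$, where $F$ is a word on $Y$ and $b(F)+n\equiv\epsilon$. Consider the following property of $\fl$:
\begin{equation}\label{eq:vanishing}
	\Hom(\cK,\cK')=0\ \text{ for kernels on $Y$ of opposite parities and equal twist.}
\end{equation}
It holds trivially if $\fl=\fh$. We shall deduce the general case from this one, using the next lemma. Let $n_\lambda(y)$ be the number of $\gamma\in R_\lambda^+$ with $y\gamma<0$.

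\begin{lemma}\label{lem:parity}
	Assume~\eqref{eq:vanishing}. Let $F$ be a word on $X$ leading from the twist $\lambda_0$ to the twist $\lambda$. Then $r_yF(i_*\delta)$ has parity $b(F)+n_\lambda(y)$ for every $y\in\IW$. Moreover, all triangles~\eqref{eq:triangle} for $\cM=F(i_*\delta)$ split.
\end{lemma}

\begin{proof}
	In the situation of~\eqref{eq:triangle} we have $n_\lambda(ys)=n_\lambda(y)+1$. So the first assertion implies that the last map of the triangle goes between kernels of opposite parities, and is zero. Thus the first assertion for $F$ implies the second for $F$.

	We prove the first by induction on the number of steps. For the empty word it follows from~\eqref{eq:base}. Appending a twist by a line bundle changes neither $b(F)$ nor $n_\lambda$.

	Suppose that we append a non-integral $J_s$. Then $n_{s\lambda}(y)=n_\lambda(ys)$, and this equals $n_\lambda(y)$ if $ys=ty$ with $t\in I$. So the assertion follows from Lemma~\ref{lem:recursion}(a).

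	Suppose that we append $B_s$. If $ys=ty$ with $t\in I$, we use Lemma~\ref{lem:recursion}(b). The remaining elements of $\IW$ come in pairs $y<ys$. For such a pair the triangle~\eqref{eq:triangle} splits by induction, so $r_yB_sF(i_*\delta)$ has parity $b(F)+1+n_\lambda(y)$. By the isomorphism in Lemma~\ref{lem:recursion}(c), $r_{ys}B_sF(i_*\delta)$ has the opposite parity, as required.
\end{proof}

\begin{lemma}\label{lem:vanishing}
	Property~\eqref{eq:vanishing} holds for every $\fl$.
\end{lemma}

\begin{proof}
	By adjunction, it suffices to show that
	\[
		\Hom\bigl(\delta,F(\delta)[n]\bigr)=\Hom\bigl(\omega,j^!F(\delta)[n]\bigr)
	\]
	vanishes when $F$ is a word on $Y$ from $\lambda_0$ to $\lambda_0$ and $b(F)+n$ is odd.

	The complex $j^!F(\delta)$ is untwisted, and is isomorphic to each of its $G_I$-translates. Its cohomology modules are holonomic, so they are flat connections on a dense open set, and hence on all of $Y$. As $Y$ is projective and simply connected, these connections are trivial.

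	The $!$-fibre of $j^!F(\delta)$ at the base point equals that of $F(\delta_0)$, where $\delta_0$ is the simple module on $Y$ supported at the base point. We now apply Lemma~\ref{lem:parity} to $\fl$ and its Borel subalgebra, whose Levi factor is $\fh$. For $y=e$ it says that this fibre lives in degrees congruent to $b(F)$. So $j^!F(\delta)$ is an iterated extension of objects $\omega[k]$ with $k\equiv b(F)$. Since $\Hom(\omega,\omega[m])=H^m(Y,\bbC)$ is zero for odd $m$, the lemma follows.
\end{proof}

We now return to modules. Call $\cM\in\Db(X,\lambda)$ \emph{good} if it is a direct summand of $F(i_*\cV)$, for some word $F$ and some simple holonomic module $\cV$ on $Y$ with any twist. For regular antidominant $\lambda$ and any $\cM\in\Db(X,\lambda)$, put
\[
	h(\cM)=\sum_{y\in\IW}h_y(\cM),\qquad
	h_y(\cM)=\sum_kv^k\bigl[\Gamma(Y,\cH^k(r_y\cM))\bigr].
\]
By Lemma~\ref{lem:cohomology}, $h(\cM)=h[V]$ if $\cM$ is the localization of $L(V)$.

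\begin{proposition}\label{prop:good}
	Let $\lambda$ be regular and antidominant, and let $\cM\in\Db(X,\lambda)$ be good. Then each $r_y\cM$ is semi-simple, and
	\[
		h(B_s\cM)=h(\cM)\,C_\alpha
	\]
	for every $s=s_\alpha\in S$ with $\alpha\in R_\lambda$.
\end{proposition}

\begin{proof}
	Let $\cM$ be a summand of $\cN=F(i_*\cV)\cong\cV*F(i_*\delta)$. By Lemmas~\ref{lem:parity} and~\ref{lem:vanishing}, $r_y\cN$ is a direct sum of shifts of objects $F'(\cV)$, where the $F'$ are words on $Y$. So $r_y\cN$ is semi-simple, and hence so is its summand $r_y\cM$.

	Suppose that $ys=ty$ with $t\in I$. Then $r_yB_s\cM\cong B_tr_y\cM$. Applying Lemma~\ref{lem:B}, for $\fl$, to each simple summand of $r_y\cM$ gives $h_y(B_s\cM)=h_y(\cM)C_\alpha$.

	Suppose that $y<ys\in\IW$. For any holonomic complex, the total length of the cohomology of the second term of~\eqref{eq:triangle} is at most the sum of the total lengths for the first and third terms. For $\cN$ we have equality, as one sees by applying $\cV*(-)$ to the splitting in Lemma~\ref{lem:parity}. Equality then holds for each summand of $\cN$. Therefore the long exact cohomology sequence of~\eqref{eq:triangle} for $\cM$ breaks into short exact sequences. By (F3), the twists by $\pm\nu$ correspond to $N\mapsto N^\alpha$. So Lemma~\ref{lem:recursion}(c) gives
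	\begin{align*}
		h_y(B_s\cM)&=v\,h_y(\cM)+h_{ys}(\cM)^\alpha,\\
		h_{ys}(B_s\cM)&=h_y(\cM)^\alpha+v^{-1}h_{ys}(\cM).
	\end{align*}
	As $y\alpha\in R_\fu$ and $ys\alpha=-y\alpha$, the sum of these is $\bigl(h_y(\cM)+h_{ys}(\cM)\bigr)C_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Call $L(V)$ good if its localization is good. By Lemma~\ref{lem:moves} and (F2), this does not depend on the antidominant weight in $W\lambda$ at which we localize. We show by induction on $\ell(V)$ that $L(V)$ is good and satisfies (a). The inductive step will also prove (b).

	If $\ell(V)=0$, the weight $\mu$ attached to $V$ is antidominant, and we localize at $\mu$. Write $V=\Gamma(\cV)$. Then $i_*\cV$ is simple, so by~\eqref{eq:ind} it is the localization of $\Delta(V)=L(V)$. Thus $L(V)$ is good, and $h[V]=[V]$ by~\eqref{eq:base}.

	Now assume that $L(V)$ is good and satisfies (a), and let $\alpha$ raise $V$. By Lemma~\ref{lem:moves} we may assume that $s=s_\alpha\in S$. Let $\cM$ be the localization of $L(V)$. Proposition~\ref{prop:good} gives
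	\begin{equation}\label{eq:step}
		h(B_s\cM)=h[V]\,C_\alpha.
	\end{equation}
	By (a), the right hand side is $[V^\alpha]$ plus terms $v^k[N]$ with $\ell(N)\leq\ell(V)$. In particular it differs from $(v+v^{-1})h[V]$. By Lemma~\ref{lem:B}, $\Gamma(B_s\cM)$ is therefore a direct sum of composition factors of $\theta_\alpha L(V)$, say
	\[
		\Gamma(B_s\cM)\cong\bigoplus_NL(N)^{\oplus a_N}.
	\]
	Taking $\fu$-invariants, we see that these $N$ lie in $\Irr$ and that $a=\sum a_N[N]$ is the constant term of~\eqref{eq:step}. Hence $h[V]C_\alpha=h(a)$, which is (b).

	Since $a_{V^\alpha}=1$, the localization of $L(V^\alpha)$ is a summand of $B_s\cM$, and so it is good. The coefficients of $h[V^\alpha]$ are bounded by those of~\eqref{eq:step}, and its constant term is $[V^\alpha]$. This gives (a) for $V^\alpha$ and completes the induction.

	Finally, $H^k(\fu,L(V))$ is semi-simple by Proposition~\ref{prop:good} and Lemma~\ref{lem:cohomology}.
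\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
	Finite length was noted after~\eqref{eq:ind}. Each $z$-eigenspace of a subquotient $M$ of $\Delta(V)$ has finite length over $\fl$. Call the formal sum of the classes of these eigenspaces the \emph{$\fl$-character} of $M$. The standard complex for $\fu$-cohomology gives
	\[
		\sum_k(-1)^k\bigl[{\textstyle\bigwedge^k}\fu^-\otimes L(V)\bigr]=\sum_Np_{N,V}(-1)[N].
	\]
	Multiplying by the class of the symmetric algebra of $\fu^-$, we obtain the stated identity for $\fl$-characters. The $\fl$-characters of the modules $L(N)$ are linearly independent, as one sees from their highest $z$-eigenspaces. So the identity holds in the Grothendieck group.
\end{proof}

It remains to treat singular central characters. Let $V'$ be any simple holonomic $\fl$-module, with central character $\chi_{\mu'}$ for an $\fl$-antidominant weight $\mu'$. Write $\mu'=y\lambda'$, where $\lambda'$ is antidominant and $y\in W$ sends the positive roots orthogonal to $\lambda'$ to positive roots. The weight $\lambda=\lambda'-2\rho$ is regular and antidominant. For $x\in W$ and $\gamma\in R^+$ we have
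\begin{equation}\label{eq:signs}
	\pair{x\lambda'}{\gamma}\in\bbZ_{>0}\quad\Longrightarrow\quad\pair{x\lambda}{\gamma}\in\bbZ_{>0},
\end{equation}
and for $x=y$ the converse holds, by the choice of $y$. In particular $y\lambda$ is $\fl$-antidominant.

For $N\in\Irr$ with $\fl$-antidominant parameter $x\lambda$, let $\overline N$ be its translate from $x\lambda$ to $x\lambda'$. By (F1) and (F3), $\overline N$ is simple or zero, and there is a unique $V\in\Irr$ with central character $\chi_{y\lambda}$ and $\overline V\cong V'$.

\begin{corollary}\label{cor:singular}
	With this notation,
	\[
		[L(V')]=\sum_{N\in\Irr}p_{N,V}(-1)\,[\Delta(\overline N)].
	\]
\end{corollary}

\begin{proof}
	Let $T$ be the translation of $\fg$-modules from $\lambda$ to $\lambda'$. If $N=\Gamma(\cN)$ with $\cN\in\Db(Y,x\lambda)$, then by~\eqref{eq:ind} and (F2) the localization of $\Delta(N)$ at $\lambda$ is $J_x^{-1}i_*\cN$. Twisting by $2\rho$ and using (F2) and (F3), we get $T\Delta(N)\cong\Delta(\overline N)$. The quotient $TL(N)$ of this module is simple or zero, so it is $L(\overline N)$ or zero. By Corollary~\ref{cor:main}, it suffices to show that $TL(V)\neq0$.

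	Since $L(V')$ occurs in $T\Delta(V)$, it equals $TL(N)$ for some composition factor $L(N)$ of $\Delta(V)$, and then $\overline N\cong V'$. By~\eqref{eq:signs},
	\[
		\ell(N)\geq\#\bigl\{\,\gamma\in R_\fu\;\big|\;\pair{\mu'}{\gamma}\in\bbZ_{>0}\,\bigr\}=\ell(V).
	\]
	By unitriangularity, $N=V$.
\end{proof}

These identities are unitriangular with respect to the eigenvalue of $z$, which takes finitely many values for a given central character of $\fg$. Inverting them gives all composition multiplicities of $\Delta(V')$.

\section{Rough structure for arbitrary simple modules}\label{sec:rough}

Let $\lambda$ be regular and antidominant. In this section $V$ is any simple $\fl$-module with central character $\chi_\mu$, $\mu\in W\lambda$. We use the standard properties of Gelfand--Kirillov dimension and of Harish-Chandra bimodules, as found in~\cite{KrL} and~\cite[Kapitel~6--10]{Ja2}.

For a finitely generated $\fl$-module $M$, put
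\[
	d(M)=\GK M,\qquad d'(M)=\GK\bigl(\cU(\fl)/\Ann M\bigr).
\]
Let $\cA$ be the category of finitely generated $Z(\fl)$-finite modules with $d(M)\leq d(V)$ and $d'(M)\leq d'(V)$. Call $M\in\cA$ \emph{negligible} if it has a finite filtration such that, for each factor, at least one of the two inequalities is strict. Tensoring with $E$ preserves $\cA$ and its Serre subcategory of negligible modules. It therefore acts on the quotient category $\overline\cA$, and so do the translation functors. Objects of $\overline\cA$ have finite length, bounded by the Bernstein multiplicity.

Each simple object of $\overline\cA$ is represented by a module $N$ with prime annihilator $Q$, and we use only such representatives. Since $N$ is $Z(\fl)$-finite, $Q$ is primitive. Proper quotients of $\cU(\fl)/Q$ have smaller dimension, so every non-negligible subquotient of $N$ has annihilator $Q$. Hence $Q$ depends only on the simple object.

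Let $\overline\Irr$ be the set of simple objects of $\overline\cA$ whose central character comes from $W\lambda$. We define $\ell$ and $C_\alpha$ on $\overline\Irr$ as before, reading~\eqref{eq:C} in $\overline\cA$. For an $\fl$-module $M$ with a central character, let $L(M)$ be the quotient of $\Delta(M)$ by the largest submodule meeting $1\otimes M$ trivially. For a simple module $N$, we define $[\Delta(V):L(N)]$ as the largest number of factors isomorphic to $L(N)$ in a finite filtration of $\Delta(V)$.

\begin{theorem}\label{thm:rough}
	The classes
	\[
		\bar h[N]=\sum_kv^k\bigl[H^k(\fu,L(N))\bigr]=\sum_{N'\in\overline\Irr}\bar p_{N',N}(v)[N'],\qquad N\in\overline\Irr,
	\]
	taken in $\overline\cA$, are well defined and satisfy {\upshape(a)} and {\upshape(b)} of Theorem~\ref{thm:main}. If $N\in\overline\Irr$ is represented by a simple module, then $[\Delta(V):L(N)]$ is the $(N,V)$-entry of the inverse of the matrix $\bigl(\bar p_{N',N''}(-1)\bigr)$.
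\end{theorem}

This covers every simple submodule or quotient $N$ of a module $E\otimes V$ that has a relevant central character. Indeed, $V$ is then a subquotient of $E^*\otimes N$, so $N$ is not negligible.

For the proof, let $A=\cU(\fl)/Q$, where $Q$ is the annihilator of an element of $\overline\Irr$. Let $\mathsf H_A$ be the category of subquotients of the bimodules $E\otimes A$. Each $\cB\in\mathsf H_A$ is a quotient of some $E\otimes A$, has finite length, and is finitely generated on both sides. The quotients of $\cU(\fl)$ by its left and right annihilators have the same dimension. Call $\cB$ \emph{small} if this dimension is less than $\GK A=d'(V)$.

\begin{lemma}\label{lem:tor}
	For $\cB\in\mathsf H_A$ and an $A$-module $M\in\cA$, the module $\Tor_1^A(\cB,M)$ is negligible. Hence $\cB\otimes_AM$, regarded as an object of $\overline\cA$, is exact in both variables.
\end{lemma}

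\begin{proof}
	Resolving $\cB$ by bimodules $E\otimes A$ shows that the $\Tor$ groups lie in $\cA$. We may assume that $\cB$ is simple. Its left annihilator $Q'$ kills $\Tor_1^A(\cB,M)$, so we may also assume that $\cB$ is not small.

	Then $\cB$ is torsion-free over $A$. Otherwise it would be torsion and, being finitely generated on the left, would be killed by a regular element of $A$. So, as a right $A$-module, $\cB$ embeds in a free module, and its non-zero submodules are faithful. It follows that $\mathcal E=\End_A(\cB)$ is a prime ring, and that the ideal $\mathcal J\subseteq\mathcal E$ of maps factoring through a free module of finite rank is non-zero.

	As a left $\cU(\fl)$-module, $\mathcal E$ embeds in a finite sum of copies of $\cB$. So it is finitely generated over its subring $\cU(\fl)/Q'$. Thus $\mathcal E$ is left noetherian of dimension $d'(V)$, the ideal $\mathcal J$ contains a regular element, and $\GK\mathcal E/\mathcal J<d'(V)$. Since $\cU(\fl)$ acts on $\Tor_1^A(\cB,M)$ through $\mathcal E/\mathcal J$, this module is negligible.
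\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
	Grade induced modules by the depth $m$ below the highest eigenvalue of $z$. Then $L(M)_m$ is the image of the Shapovalov map
	\[
		\cU(\fu^-)_m\otimes M\to\cU(\fu)_m^*\otimes M,
	\]
	which is natural in $M$. Let $\cB\in\mathsf H_A$ have a left central character, and let $M\in\cA$ be an $A$-module. The Shapovalov map for $\cB\otimes_AM$ is obtained from that for $\cB$ by tensoring with $M$. By Lemma~\ref{lem:tor}, the natural surjection $L(\cB)\otimes_AM\to L(\cB\otimes_AM)$ has negligible kernel in each degree. Applying the same lemma to the standard complex gives
	\begin{equation}\label{eq:tensor}
		H^k\bigl(\fu,L(\cB\otimes_AM)\bigr)\cong H^k\bigl(\fu,L(\cB)\bigr)\otimes_AM\quad\text{in }\overline\cA.
	\end{equation}
	Here only finitely many degrees contribute, by the Casselman--Osborne lemma on the action of $Z(\fl)$ on $\fu$-cohomology. Taking $\cB=A$, we see that the class of $H^k(\fu,L(M))$ is additive in the $A$-module $M$, and vanishes if $M$ is negligible. So $\bar h$ is well defined.

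	Fix $N\in\overline\Irr$ and let $A=\cU(\fl)/\Ann N$. The simple objects of $\mathsf H_A$ are simple $(\fl\oplus\fl)$-modules. They are holonomic, because $G_I$ has finitely many orbits on $Y\times Y$. So Theorem~\ref{thm:main}, for the parabolic subalgebra $\fp\oplus\fl$ of $\fg\oplus\fl$, applies to those whose left central character comes from $W\lambda$. Their span is stable under $h$ and under the operators $C_\alpha$, $\alpha\in\Pi_\lambda$. On this span define
	\[
		\Phi[\cB]=[\cB\otimes_AN].
	\]
	The map $\Phi$ preserves central characters and kills small bimodules. By~\eqref{eq:tensor} and the additivity just proved, $\Phi h=\bar h\Phi$.

	We claim that $\Phi$ commutes with $C_\alpha$. It commutes with translation functors, so we only need to check that it respects the distinction between the last two cases of~\eqref{eq:C}. Let $\cB$ be simple and not small, with left annihilator $Q'$, and put $A'=\cU(\fl)/Q'$. Every composition factor $N'$ of $\cB\otimes_AN$ in $\overline\cA$ has annihilator $Q'$. If $\theta_\beta A'=0$, then $\theta_\beta$ kills both $\cB$ and $N'$. Otherwise the image of the adjunction map $\theta_\beta A'\to A'$ is a non-zero ideal $\mathcal J'$. Then $\theta_\beta\cB$ maps onto $\mathcal J'\cB\neq0$, and $\theta_\beta N'$ maps onto $\mathcal J'N'$, which is not negligible. This proves the claim.

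	Let $\cB_0$ be a minimal non-zero ideal of $A$. Then $A/\cB_0$ is small, so $\Phi[\cB_0]=[N]$. Applying $\Phi$ to (a) and (b) for $\cB_0$ gives (a) and (b) for $N$.

	We turn to the multiplicities. Call a graded $\fg$-module negligible if it is so in each degree. For $N'\in\overline\Irr$ and a submodule $M\subseteq L(N')$, we have an injection and a surjection
	\[
		M_m\hookrightarrow\cU(\fu)_m^*\otimes M_0,\qquad
		\cU(\fu^-)_m\otimes(N'/M_0)\twoheadrightarrow(L(N')/M)_m.
	\]
	So either $M$ or $L(N')/M$ is negligible.

	Next, let $M$ be a non-negligible subquotient of $\Delta(V)$, and take the least $m$ such that $M_m$ is not negligible. The components of smaller depth generate a negligible submodule. Modulo this submodule, $\fu$ kills $M_m$. Hence $M$ has a subquotient $L(N')$, where $N'$ represents a composition factor of $M_m$ in $\overline\cA$. The central character of $\Delta(V)$ forces $N'\in\overline\Irr$, and leaves only finitely many possibilities for $m$. We use induction on the total length in $\overline\cA$ of the components in these degrees. It shows that $\Delta(V)$ has a finite filtration whose factors are negligible or of the form $L(N')$, $N'\in\overline\Irr$.

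	Now let $N$ be a non-negligible simple module. If $N'\cong N$ in $\overline\cA$, then $N$ is a subquotient of $N'$, so in the construction we may take $N'=N$. The remaining factors have no subquotient $L(N)$. By Schreier refinement, $[\Delta(V):L(N)]$ is the number of factors $L(N)$ in this filtration. The proof of Corollary~\ref{cor:main}, with $\fl$-characters taken in $\overline\cA$, identifies this number with the stated matrix entry.
\end{proof}

\section{Two examples}\label{sec:examples}

In this section $\lambda$ is integral, regular and antidominant. For an $\fl$-module $N$ with central character $\chi_\lambda$ and $y\in\IW$, let $N_y$ be its translate to $y\lambda$. Let $F$ be the simple finite dimensional $\fl$-module with central character $\chi_\lambda$.

First let $I=\{s\}$ with $s=s_\beta$. Then $Y=\bbP^1$, so every simple $\fl$-module is holonomic. Write $c_{w,x}$ for the multiplicity of the simple $\fg$-module of highest weight $x\lambda-\rho$ in the Verma module of highest weight $w\lambda-\rho$.

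\begin{proposition}
	Let $V$ be an infinite dimensional simple $\fl$-module with central character $\chi_\lambda$, and let $m=[\theta_\beta V:F]$. Then, for $w\in\IW$,
	\[
		[\Delta(V_w)]=\sum_{y\in\IW}\Bigl(c_{w,y}\,[L(V_y)]+m\,c_{w,sy}\,[L(F_y)]\Bigr).
	\]
\end{proposition}

\begin{proof}
	If $V$ is the simple Verma module $V^0$, then $m=1$ and the formula is the definition of the $c_{w,x}$. In general, Lemma~\ref{lem:B} gives $[\theta_\beta V]=2[V]+m[F]$. Hence the linear map $\Phi$ with $[V^0_y]\mapsto[V_y]$ and $[F_y]\mapsto m[F_y]$ commutes with all $C_\alpha$. By Theorem~\ref{thm:main} and induction on $\ell$, it commutes with $h$. The formula now follows from Corollary~\ref{cor:main}.
\end{proof}

Next let $\fg=\mathfrak{sl}_4$, $I=\{s_1,s_3\}$ and $\lambda=-\rho$, so that $Y=\bbP^1\times\bbP^1$. Let $V=\Gamma(\cV)$ for a simple holonomic $\cD_Y$-module $\cV$ that is not pulled back from either factor. All such $V$ have the same annihilator, namely the minimal primitive ideal with central character $\chi_\lambda$. Put
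\[
	V'=\Gamma(B_{s_1}\cV),\qquad V''=\Gamma(B_{s_3}\cV).
\]
Let $b_k$ be the dimension of the $k$th cohomology of the direct image of $\cV$ to a point. We write $C_j$ for $C_{\alpha_j}$, and abbreviate $s_2s_1$ to $21$, and so on. Then
\[
	[V]C_1=[V'],\qquad[V']C_3=(b_{-1}v^{-1}+b_0+b_1v)[F].
\]
The recursion gives
\begin{align*}
	h[V_2]&=[V_2]+v[V],\\
	h[V_{21}]&=[V_{21}]+v[V_2]+v[V'],\\
	h[V_{23}]&=[V_{23}]+v[V_2]+v[V''],\\
	h[V_{213}]&=h[V_{21}]\,C_3-b_{-1}[F]\\
	&=[V_{213}]+v[V_{21}]+v[V_{23}]+v^2[V_2]+(b_0v+b_1v^2)[F].
\end{align*}
Setting $v=-1$ and inverting, we find
\[
	[\Delta(V_{213}):L(F)]=[V':F]+[V'':F]+b_0-b_1.
\]
For instance, let $\cV$ be the direct image of the structure sheaf of a smooth irreducible curve of genus $g$ in $Y$ that is not a fibre of either projection. Then $[V':F]=[V'':F]=b_1=1$ and $b_0=2g$, so
\[
	[\Delta(V_{213}):L(F)]=2g+1.
\]
Curves of bidegree $(2,g+1)$ give every genus. Thus these multiplicities are unbounded, although the annihilator of the inducing module is fixed.

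\end{document}
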